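\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\I}{\mathbb I}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}

\title[Degenerate Principal Series of Split Groups]{The Degenerate Principal Series of Split $p$-adic Groups: Modular Reducibility and the Braverman--Kazhdan Schwartz Space}
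\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 20C08, 11F70}

\begin{document}

\begin{abstract}
We determine when a representation of a split $p$-adic group, induced from a character of an arbitrary parabolic subgroup, is irreducible over $\Fl$. The criterion is explicit and holds for every prime $\ell\neq p$. The same argument bounds the poles of the intertwining operators between these representations. We deduce that the Schwartz spaces of Braverman and Kazhdan have bounded support and are local, in all types and for all parabolic subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split reductive group over a non-Archimedean local field of residual characteristic $p$. A degenerate principal series of $G$ is a representation $I_P(\chi)$, obtained by normalized induction from a character $\chi$ of the Levi subgroup $M$ of a parabolic subgroup $P$. For complex $\chi$ and maximal $P$, the points of reducibility have been found type by type \cite{KR,Ja,BJ,Mui,CJ}. That line of work ends with the computer-assisted treatment of $E_8$ by Halawi and Segal \cite{HS}.

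Here we take all $G$ and all $P$ together, and study the whole family $\chi\mapsto I_P(\chi)$ over a ring of integers. We ask two questions:
\begin{itemize}
\item If $\chi$ takes values in $\Fl$, with $\ell\neq p$, when is $I_P(\chi)$ irreducible?
\item What are the denominators of the intertwining operators on the family, and what do they imply for the Schwartz space of $[P,P]\backslash G$?
\end{itemize}
Theorem~\ref{Thm:Main} answers the first completely, with no condition on $p$, on $\ell\ne p$, or on the ramification of $\chi$. There are three causes of reducibility. Two are visible over $\C$: a pole of an explicit product of abelian $L$-factors, and a non-trivial $R$-group. The third is $\ell$-torsion in a certain fundamental group. It follows that \emph{$I_P(\chi)$ is irreducible if and only if all of its lifts $I_P(\tilde\chi)$ to characteristic zero are irreducible}. For example, the reducibility tables of \cite{HS} govern $E_8$ modulo every $\ell\neq p$, including $2$, $3$ and $5$.

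The second question comes from Braverman and Kazhdan \cite{BK1,BK2}. They constructed Fourier transforms between the spaces $[P,P]\backslash G$ with a common Levi subgroup, and used them to define a Schwartz space. They conjectured that its elements have bounded support in the affine closure, and the space is also expected to be of local nature there. Theorem~\ref{Thm:Schwartz} proves both statements. It also characterizes the Schwartz functions as the smooth $L^2$-functions all of whose Fourier transforms have bounded support.

Over $\C$ the irreducibility criterion is not new. For the Borel subgroup it goes back to Muller and Kato \cite{Mul,Kat}. In general it follows from Aubert duality \cite{Au}, the standard module theorem \cite{CS,MuS,HM} and the theory of $R$-groups \cite{Si}. That proof rests on unitarity and on the Langlands classification, neither of which is available modulo $\ell$. The closest modular results that we know are those of Vign\'eras and M\'inguez--S\'echerre for $GL_n$ and its inner forms \cite{Vi,MS}, and those of Dat on cuspidal induction and generic irreducibility \cite{Da1}.

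For the second question, the closest work is that of Hsu \cite{Hsu}, which follows \cite{Ik,GL,GHL}. He treats maximal parabolic subgroups of the classical groups and of $G_2$. Our bound on poles also covers $F_4$, $E_6$, $E_7$ and $E_8$. It is a counterpart, for characters, of the holomorphy studied by Casselman and Shahidi for generic tempered data \cite{CS}. Jantzen filtrations \cite{Ci} and poles of spherical Eisenstein series \cite{Heg} are related subjects of recent work, which we do not use.

The proofs rest on one construction. We induce the class of a point of a Springer fibre to the centralizer of the nilpotent element, and extend it to the Steinberg variety. This gives an integral element of an affine Hecke algebra, whose action on the family can be computed exactly. The $K$-theoretic model and its filtration by nilpotent orbits are due to Kazhdan--Lusztig and Ginzburg \cite{KL,CG}; see \cite{Xi} for the related theory of cells over general fields. Building the Hecke algebra from intertwining operators is an idea found in \cite{Hei}.

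The sections are arranged as follows:
\begin{itemize}
\item Section~\ref{Sec:Prelim} fixes notation and constructs the Hecke algebra that acts on the family.
\item Section~\ref{Sec:Main} states the main theorem, works out the case of $E_8$, and proves the theorem assuming Proposition~\ref{Prop:Key}.
\item Section~\ref{Sec:Springer} proves Proposition~\ref{Prop:Key}.
\item Section~\ref{Sec:Schwartz} treats the Schwartz space.
\end{itemize}

We do not determine the composition series of a reducible $I_P(\chi)$. On the other question of \cite{HS}, the length of the socle and cosocle, we give only a sufficient condition for a unique irreducible quotient.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Groups, Characters and Representations}\label{Subsec:Notation}

\subsubsection{Groups}
\begin{enumerate}
\item $F$ is a non-Archimedean local field, with integers $\cO$, uniformizer $\varpi$, residue field of order $q$ and absolute value $\nu$. We identify $F$-groups with their $F$-points.

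\item $G$ is split, connected and reductive, with simply connected derived group. Every split group is the quotient of such a group by a split central torus, and the quotient map is onto on $F$-points. So this assumption costs nothing for questions of irreducibility.

\item $B=TU\subset P=MU_P$ are a Borel subgroup and a parabolic subgroup, with opposites $\bar B$ and $\bar P$. The letters $Q,Q'$ denote parabolic subgroups with the same Levi subgroup $M$. The Weyl group is $W$.

\item $Y=X_*(T)$, and $R\supset R^+$ are the coroots and the positive coroots. We regard them as the roots of the complex dual group $\hat G$. The coroots of $M$ are $R_M$, with base $\Delta_M$, and $\rho_M$ is the half-sum of the positive roots of $M$.

\item $Y_M=Y/\Z R_M$ is a lattice, and $y\mapsto\bar y$ is the projection. It is the character lattice of the centre $\hat Z$ of $\hat M$, and $M/M^{der}=Y_M\otimes F^\times$.

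\item $\varphi:SL_2(\C)\to\hat M$ is a principal homomorphism, with cocharacter $2\rho_M$ and nilpotent element $e=\sum_{\alpha\in\Delta_M}e_\alpha$. As a representation of $\hat Z\times SL_2$,
\[
\hat{\mathfrak g}/\hat{\mathfrak m}=\bigoplus_{(\beta,n)\in\Sigma}\C_\beta\otimes\operatorname{Sym}^n\C^2 .
\]
The elements of the multiset $\Sigma$ are called \textbf{strings}. Those lying in $\hat\fu_Q$ form $\Sigma_Q$. Thus $\Sigma=\Sigma_Q\sqcup\Sigma_{\bar Q}$, and $\beta\mapsto-\beta$ exchanges the two parts.

\item $W(M)=\{w\in W: w\Delta_M=\Delta_M\}$. The centralizer $\hat C$ of $\varphi$ in $\hat G$ is reductive, with maximal torus $\hat Z$ and root system $\Psi=\{\beta:(\beta,0)\in\Sigma\}$. We have $N_{\hat C}(\hat Z)/\hat Z=W(M)$. Indeed, $N_{\hat C}(\hat Z)$ normalizes $\hat M$ and its pinning, and every element of $W(M)$ has a representative that preserves this pinning.
\end{enumerate}

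\subsubsection{Characters}
\begin{enumerate}
\item The coefficients $(\Lambda,k)$ are either $(\C,\C)$ or $(\overline\Z_\ell,\Fl)$ with $\ell\neq p$. In the second case we fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. In both cases $q^{1/2}$ is the positive root, or its image in $k$.

\item For a smooth character $\chi:M\to k^\times$ and $\beta\in Y_M$, put $\chi_\beta=\chi\circ\beta$, a character of $F^\times$. Let $W_\chi$ be the stabilizer of $\chi$ in $W(M)$, and put
\[
\Psi_\chi=\{\beta\in\Psi:\chi_\beta=1\},\qquad \pi_1(\chi)=\Hom(Y_M,\Z)/\Z\Psi_\chi^\vee .
\]
The Weyl group $W(\Psi_\chi)$ is a subgroup of $W_\chi$.

\item $A=\Lambda[Y]$ and $A_M=\Lambda[Y_M]$ have bases $\theta_y$ and fraction fields $\K$ and $\K_M$. Define $\iota:A\to A_M$ by $\iota(\theta_y)=q^{-\langle\rho_M,y\rangle}\theta_{\bar y}$. For $\alpha\in R$,
\begin{equation}\label{Eq:iota}
\iota(1-\theta_\alpha)\neq0,\qquad\text{and}\qquad \iota(1-q\theta_\alpha)=0\iff\alpha\in\Delta_M .
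\end{equation}
The maps $\iota\circ w$, $w\in W$, are distinct. Indeed, if $\iota\circ w=\iota$, then $w$ lies in $W_M$ and fixes $\rho_M$.

\item $\eta:Y_M\otimes\cO^\times\to\Lambda^\times$ is a smooth character whose order is invertible in $\Lambda$. We also view it as a character of $T(\cO)$. Every $\chi$ extends the reduction of exactly one such $\eta$. It then defines a homomorphism $A_M\to k$ by $\theta_y\mapsto\chi_y(\varpi)$, which we write $a\mapsto a(\chi)$.

\item $R_\eta=\{\alpha\in R:\eta\circ\alpha=1\}$ is a closed subsystem containing $R_M$. The stabilizer of $\eta$ in $W$ is $W_\eta=W(R_\eta)\rtimes\Omega$, where $\Omega$ preserves $R_\eta^+$. Put
\[
\cW=\{w\in W_\eta: w^{-1}\Delta_M\subset R^+\},\qquad W_\eta(M)=W_\eta\cap W(M)\subset\cW .
\]

\item Taking products over the strings $(\beta,n)\in\Sigma_{Q'}\setminus\Sigma_Q$ with $\eta\circ\beta=1$, set
\[
a_{Q|Q'}=\prod(1-q^{n/2}\theta_\beta),\qquad b_{Q|Q'}=\prod(1-q^{-1-n/2}\theta_\beta).
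\]
Over $\C$ their values are $\prod L(-\frac n2,\chi_\beta)^{-1}$ and $\prod L(1+\frac n2,\chi_\beta)^{-1}$. Put $a_Q=a_{\bar Q|Q}$ and $b_Q=b_{\bar Q|Q}$. Write $a_Q=a_Q^0a_Q^+$, separating the strings with $n=0$ from those with $n>0$. Telescoping along each string gives
\begin{equation}\label{Eq:Telescope}
\prod_{\alpha\in R_\eta\text{ in }\hat\fu_{Q'}\cap\hat\fu_{\bar Q}}\iota\Big(\frac{1-q^{-1}\theta_\alpha}{1-\theta_\alpha}\Big)=\frac{b_{Q|Q'}}{a_{Q|Q'}} .
\end{equation}
\end{enumerate}

\subsubsection{Representations}
\begin{enumerate}
\item $I_Q(\chi)=i_Q^G\chi$ is the normalized induction, a smooth representation over $k$.

\item Let $X_Q=M^{der}U_Q\backslash G$. The torus acts on functions on $X_Q$ by $(t\cdot f)(g)=\delta_Q^{-1/2}(t)f(tg)$. Let $\I_Q$ be the $\eta$-eigenspace of $T(\cO)$ in $C_c^\infty(X_Q,\Lambda)$, and let $\theta_y$ act through $y(\varpi)$. Then $\I_Q$ is induced from the universal $A_M$-valued character extending $\eta$, and its specialization at $\chi$ is $I_Q(\chi)$. For $Q=B$ we write $\Pi$ or $\Pi_\eta$.

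\item Specialization by $\iota$, followed by integration over $(B\cap M)\backslash M$, gives a surjection $\pr=\pr_P:\Pi\to\I_P$. It satisfies $\pr\circ a=\iota(a)\pr$ for $a\in A$. Root subgroups carry the measure that gives $\cO$ volume one.

\item The intertwining operator $J_{Q|Q'}$ is integration over $U_Q\cap U_{\bar Q'}$. The orbits of this unipotent group on the quasi-affine variety $X_{Q'}$ are closed. So $J_{Q|Q'}$ sends $\I_{Q'}$ to $\Lambda$-valued functions on $X_Q$. These are the Laurent expansions of the usual rational operator $\I_{Q'}\to\I_Q\otimes\K_M$. We use the standard product formula and the compatibility with induction in stages \cite[\S\S IV.1--IV.3]{Wa}. Put
\[
J^*_{Q|Q'}=a_{Q|Q'}J_{Q|Q'} .
\]
In rank one, the composite of the two opposite operators is a power of $q$ if $\alpha\notin R_\eta$, and is $\prod_\pm(1-q^{-1}\theta_{\pm\alpha})/(1-\theta_{\pm\alpha})$ otherwise. By \eqref{Eq:Telescope}, there is an integer $c$ with
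\begin{equation}\label{Eq:Composite}
J^*_{P|\bar P}\,J^*_{\bar P|P}=q^{c}\,b_Pb_{\bar P}.
\end{equation}

\item Let $r$ be the normalized Jacquet functor for $\bar B$. Second adjointness holds over $\Lambda$ \cite{Da2,DHKM}, and its unit is the inclusion of the functions supported on the open Bruhat cell. It identifies $\Hom_G(\Pi,V)$ with the $\eta$-eigenspace $r(V)^\eta$, for every smooth $\Lambda[G]$-module $V$.

\item By the geometric lemma, $r(\I_P)$ is filtered by free $A_M$-modules of rank one, indexed by $W_M\backslash W$. The group $T(\cO)$ acts on them by the corresponding conjugates of $\eta$. Hence it acts on $r(\I_P)$ through a finite group of order invertible in $\Lambda$. It follows that
\[
E:=\Hom_G(\Pi,\I_P)
\]
is free of rank $|W_M\backslash W_\eta|=|\cW|$ over $A_M$, and that $E\to\Hom_G(\Pi,I_P(\chi))$ is onto. It also follows that $r(V)$ is the direct sum of its $T(\cO)$-eigenspaces for every $V\subset I_P(\chi)$.
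\end{enumerate}

\subsection{The Hecke Algebra}

Fix an additive character of $F$ of conductor $\cO$. We use the Gelfand--Graev action $w\mapsto\Phi_w$ of $W$ on $L^2(U\backslash G)$; see \cite{Kaz,BK1}. It is unitary, commutes with $G$, and satisfies $\Phi_w\circ t=w(t)\circ\Phi_w$ for $t\in T$. For a simple coroot $\alpha$, the space $U\backslash G$ is fibred by punctured symplectic planes, and $\Phi_{s_\alpha}$ is the Fourier transform along the fibres.

\begin{Lem}\label{Lem:Fourier}
\begin{enumerate}
\item If $wR_\eta^+\subset R^+$, then $\Phi_w$ maps $\Pi_\eta$ bijectively onto $\Pi_{w\eta}$.
\item If $\alpha$ is a simple root of $R_\eta^+$, then $(1-q^{-1}\theta_\alpha)(\Phi_{s_\alpha}-1)\Pi\subset(1-\theta_\alpha)\Pi$.
\end{enumerate}
\end{Lem}

\begin{proof}
First let $\alpha$ be simple in $R^+$. Suppose that $\eta\circ\alpha\neq1$. On each fibre, the Fourier transform of $f\in\Pi_\eta$ is an eigenfunction for a non-trivial character of $\cO^\times$. It therefore vanishes near the origin. It is also $\Lambda$-valued, so $\Phi_{s_\alpha}\Pi_\eta\subset\Pi_{s_\alpha\eta}$. As $\Phi_{s_\alpha}^2=1$, a reduced expression for $w$ now gives (1).

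Suppose that $\eta\circ\alpha=1$. On a fibre, $f$ is a $\Lambda$-combination of characteristic functions $1_L$ of lattices $L\subset F^2$, and $\theta_\alpha1_L=q1_{\varpi L}$. If $L$ has volume $q^{-m}$, then $\Phi_{s_\alpha}1_L=q^{-m}1_{\varpi^{-m}L}=\theta_\alpha^{-m}1_L$. Moreover, $(1-q^{-1}\theta_\alpha)1_L=1_L-1_{\varpi L}$ vanishes near the origin. This proves (2) when $\alpha$ is simple in $R^+$. In general, choose $w$ with $wR_\eta^+\subset R^+$ and $w\alpha$ simple, and conjugate by $\Phi_w$.
\end{proof}

So $W_\eta$ acts semilinearly on $\Pi\otimes_A\K$. We renormalize this action by putting
\[
N_w=\mathsf d\,\Phi_w\,\mathsf d^{-1},\qquad \mathsf d=\prod_{\alpha\in R_\eta^+}(1-q^{-1}\theta_\alpha),
\]
and we let $\K\rtimes W_\eta$ act through $w\mapsto N_w$. Let $\cH\subset\K\rtimes W_\eta$ be the subring generated by $A$, $\Omega$ and the elements
\[
D_\alpha=\frac{1-q\theta_\alpha}{1-\theta_\alpha}(s_\alpha-1),\qquad\alpha\text{ simple in }R_\eta^+ .
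\]
We have $N_w=\Phi_w$ for $w\in\Omega$, and $D_\alpha$ acts as
\[
-q\theta_\alpha\frac{1-q^{-1}\theta_\alpha}{1-\theta_\alpha}(\Phi_{s_\alpha}-1)-(1+\theta_\alpha).
\]
By Lemma~\ref{Lem:Fourier}, $\cH$ preserves $\Pi$. It therefore acts on $\Hom_G(\Pi,V)$ by composition, for every $V$.

\begin{Lem}\label{Lem:Basis}
The maps $\phi_w=\pr\circ N_w$, $w\in\cW$, are well defined and form a basis of $E\otimes\K_M$. For $h=\sum_uc_uu\in\cH$ and $x\in\cW$,
\begin{equation}\label{Eq:Action}
\phi_x\circ h=\sum_{u:\,xu\in\cW}\iota(xc_u)\,\phi_{xu}.
\end{equation}
\end{Lem}

\begin{proof}
Since $(1-q\theta_\alpha)s_\alpha\in\cH$ for simple $\alpha$, a reduced expression shows that
\[
\prod_{\alpha\in R_\eta^+,\ w^{-1}\alpha<0}(1-q\theta_\alpha)\cdot w\in\cH\qquad(w\in W_\eta).
\]
For $w\in\cW$, the map $\iota$ does not kill this product, by \eqref{Eq:iota}. So $\phi_w$ is defined. The same statement for $w^{-1}$ shows that $N_w\Pi$ contains $\prod(1-q\theta_\gamma)\Pi$, for certain negative coroots $\gamma$. So $\phi_w\neq0$. We have $\phi_w\circ a=\iota(wa)\phi_w$ for $a\in A$, and these weights are distinct. As $E$ has rank $|\cW|$, the $\phi_w$ form a basis.

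Invert all the $1-\theta_\alpha$ in $A$, which $\iota$ allows. Each of the two terms of $D_\alpha$ preserves the resulting localization of $\Pi$. Hence so does each $c_uN_u$, and $c_u$ lies in the localized ring. Thus $\phi_x\circ c_uN_u$ is an element of $E\otimes\K_M$ of weight $\iota\circ xu$. If $xu\in\cW$, it equals $\iota(xc_u)\phi_{xu}$. Otherwise this weight does not occur, and the element is zero.
\end{proof}

Two intertwining operators can be read off from this basis. Let $\ev:\I_{\bar P}\to A_M$ be evaluation at $1$ in the induced picture. It factors through $r(\I_{\bar P})$. Viewing $E$ inside $r(\I_P)$, we obtain a linear form $\epsilon=\ev\circ J_{\bar P|P}:E\to\K_M$.

\begin{Lem}\label{Lem:Identify}
\begin{enumerate}
\item For $\phi\in E$, the coefficient of $\phi_1=\pr$ in $\phi$ is $\epsilon(\phi)$.
\item Let $\Lambda=\C$. There are $w\in\cW$ and a surjection $\sigma:\Pi\to\I_{\bar P}$ with $b_{\bar P}\,\phi_w=J^*_{P|\bar P}\circ\sigma$.
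\end{enumerate}
\end{Lem}

\begin{proof}
(1) The form $\epsilon$ has weight $\iota$, so it kills $\phi_w$ for $w\neq1$. The element of $r(\I_P)$ attached to $\pr$ is the class of $\pr(f)$, where $f$ is supported on the open cell and has integral $1$ over $\bar U$. As $\epsilon\circ\pr$ is integration over $\bar U$, we get $\epsilon(\phi_1)=1$.

(2) Let $B'=(B\cap M)U_{\bar P}=w'Bw'^{-1}$. Choose $w\in W(R_\eta)$ with $wR_\eta^+=R_\eta\cap w'R^+$. Then $w\in\cW$, and $\Phi_{w'^{-1}w}$ is bijective on $\Pi$ by Lemma~\ref{Lem:Fourier}(1). By Tate's functional equation, $\Phi_{s_\alpha}$ is the rank one intertwining operator multiplied by a $\gamma$-factor. Up to a unit, this factor is $(1-\theta_{-\alpha})/(1-q^{-1}\theta_\alpha)$ in the unramified case, and $1$ otherwise. Apply this to a reduced expression for $w'$. We obtain a $G$-isomorphism $\tau:\Pi\to\I_{B'}$ with
\[
\Phi_w=\prod_\alpha\frac{1-\theta_{-\alpha}}{1-q^{-1}\theta_\alpha}\,J_{B|B'}\circ\tau,\qquad\text{hence}\qquad
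N_w=\prod_\alpha\frac{1-\theta_{-\alpha}}{1-q^{-1}\theta_{-\alpha}}\,J_{B|B'}\circ\tau .
\]
Here $\alpha$ runs over the elements of $R_\eta$ in $\hat\fu_P$. Now use \eqref{Eq:Telescope} and $\pr_P\circ J_{B|B'}=J_{P|\bar P}\circ\pr_{\bar P}$, and take $\sigma=\pr_{\bar P}\circ\tau$.
\end{proof}

\section{The Main Theorem}\label{Sec:Main}

Consider the following conditions on a character $\chi:M\to k^\times$:
\begin{itemize}
\item[(A)] $\chi_\beta\neq\nu^{\pm(1+n/2)}$, as $k^\times$-valued characters, for every $(\beta,n)\in\Sigma_P$.
\item[(B)] $W_\chi=W(\Psi_\chi)$.
\item[(C)] $\pi_1(\chi)$ has no element of order $\ell$. This condition is empty for $k=\C$.
\end{itemize}
Condition (A) says that $b_P(\chi)b_{\bar P}(\chi)\neq0$.

\begin{Thm}\label{Thm:Main}
Let $k=\C$ or $k=\Fl$ with $\ell\neq p$.
\begin{enumerate}
\item $I_P(\chi)$ is irreducible if and only if \textup{(A)}, \textup{(B)} and \textup{(C)} hold.
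\item For $k=\Fl$, the representation $I_P(\chi)$ is irreducible if and only if the complex representation $I_P(\tilde\chi)$ is irreducible for every lift $\tilde\chi:M\to\overline\Z_\ell^\times$ of $\chi$.
\item $J^*_{Q|Q'}$ maps $\I_{Q'}$ into $\I_Q$. Thus $J^*_{Q|Q'}(\chi)$ is defined for every $\chi$. Over $\C$, this says that
\[
\prod_{(\beta,n)\in\Sigma_{Q'}\setminus\Sigma_Q}L(-\tfrac n2,\chi_\beta)^{-1}\,J_{Q|Q'}(\chi)
\]
is everywhere holomorphic.
\item Assume \textup{(B)}, \textup{(C)} and $b_{\bar P}(\chi)\neq0$. Then every proper subrepresentation of $I_P(\chi)$ lies in the kernel of $J^*_{\bar P|P}(\chi)$. If also $a_P(\chi)\neq0$, then $I_P(\chi)$ has a unique irreducible quotient, namely the image of this operator.
\end{enumerate}
\end{Thm}

To illustrate, let $G$ be of type $E_8$ and let $P_i$ be a maximal parabolic subgroup, in Bourbaki's labelling. Then $Y_M=\Z$, and $\chi=\mu\circ\omega_i$ for a character $\mu$ of $F^\times$. The Clebsch--Gordan rule gives the strings $(j,n)\in\Sigma_{P_i}$ in Table~\ref{Tab:E8}.

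\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
$i$ & $j=1$ & $j=2$ & $j=3$ & $j=4$ & $j=5$ & $j=6$\\\hline
1 & 21,15,11,9,3 & 12,0 &&&&\\
2 & 15,11,9,7,5,3 & 12,8,4,0 & 7 &&&\\
3 & 11,9,7,5,3,1 & 12,8,6,4,0 & 7,5 & 6 &&\\
4 & 7,5,5,3,3,1 & 8,6,4,4,2,0 & 7,5,3,1 & 6,4,2 & 3,1 & 4\\
5 & 9,7,5,5,3,3,1 & 8,6,4,4,2,0 & 7,5,3,1 & 6,2 & 3 &\\
6 & 12,10,8,6,4,2 & 10,8,6,2 & 10,4 & 2 &&\\
7 & 17,15,9,7,1 & 16,8,0 & 1 &&&\\
8 & 27,17,9 & 0 &&&&\\\hline
\end{tabular}
\caption{The values of $n$ for the strings $(j,n)$ of $E_8$.}\label{Tab:E8}
\end{table}

In every row $W(M)=\{\pm1\}$. Moreover $\Psi=\{\pm2\}$, except that $\Psi=\emptyset$ for $i=6$. So (C) always holds, and (B) fails only when $i=6$ and $\mu^2=1$.

\begin{Cor}
Over $\C$, and over $\Fl$ for every $\ell\neq p$, the representation $I_{P_i}(\mu\circ\omega_i)$ of $E_8$ is reducible exactly in the following cases:
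\begin{itemize}
\item $\mu^j=\nu^{\pm(1+n/2)}$ for some string $(j,n)$ in row $i$;
\item $i=6$ and $\mu^2=1$.
\end{itemize}
\end{Cor}

Over $\C$ these are the reducibility points of \cite[Theorem 3.1]{HS}.

The proof of Theorem~\ref{Thm:Main} takes up the rest of this section. We first show that the three conditions are necessary. We then construct an operator of rank one, and use it to bound the poles and to prove irreducibility. These later steps depend on the following statement, which is proved in Section~\ref{Sec:Springer}.

\begin{Prop}\label{Prop:Key}
For $z\in\Z[Y_M]$ and $w\in\cW$ there is an element $h_{z,w}\in\cH$ such that, for $x\in\cW$,
\[
\phi_x\circ h_{z,w}=\begin{cases}x\big(z\,a_P^+\,b_{\bar P}\big)\,\phi_{xw},&x\in W_\eta(M),\\0,&\text{otherwise.}\end{cases}
\]
\end{Prop}

\subsection{Reducibility}

We begin with the known complex case.

\begin{Lem}\label{Lem:Complex}
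Let $k=\C$. If \textup{(A)} or \textup{(B)} fails, then $I_P(\chi)$ is reducible.
\end{Lem}

\begin{proof}
By Aubert duality \cite{Au}, $I_P(\chi)$ has the same length as $i_P^G(St_M\otimes\chi)$, and this length does not depend on $P$. So it suffices to find a Levi subgroup $L\supset M$ such that the induction of $St_M\otimes\chi$ to $L$ is reducible.

Let $M$ be maximal in $L$. By multiplicativity \cite{Sh}, the local coefficient of $St_M\otimes\chi$ for a parabolic subgroup of $L$ is a product of abelian $\gamma$-factors. Up to a nowhere vanishing holomorphic factor, it telescopes to
\begin{equation}\label{Eq:LocalCoefficient}
\prod\frac{L(1+\frac n2,\chi_\beta^{-1})}{L(\frac n2,\chi_\beta)},
\end{equation}
where the product is over the strings in the dual nilradical.

If (A) fails, then $\chi_\beta=\nu^{1+n/2}$ for some $(\beta,n)\in\Sigma$. Choose $L$ and its parabolic subgroup so that the dual nilradical contains this string. Then $\chi$ is strictly dominant, so the standard intertwining operator is holomorphic and non-zero at $\chi$. Also, \eqref{Eq:LocalCoefficient} has a pole at $\chi$. Hence the Whittaker functional vanishes on the image of the operator, and this image is a proper subrepresentation.

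If (B) fails, let $L$ be the Levi subgroup whose coroots are those killed by $|\chi|$. Its Weyl group contains $W_\chi$, and $\chi$ is unitary up to a character of $L$. On the unitary axis, a corank one Plancherel density is a constant times the squared absolute value of \eqref{Eq:LocalCoefficient}. It vanishes exactly when one of the strings is $(\beta,0)$ with $\chi_\beta=1$. So the $R$-group is $W_\chi/W(\Psi_\chi)\neq1$, and the Knapp--Stein dimension theorem \cite{Si} gives reducibility.
\end{proof}

\begin{Lem}\label{Lem:Lift}
Let $k=\Fl$.
\begin{enumerate}
\item If $I_P(\tilde\chi)$ is reducible for some lift $\tilde\chi$ of $\chi$, then $I_P(\chi)$ is reducible.
\item If \textup{(A)}, \textup{(B)} or \textup{(C)} fails for $\chi$, then \textup{(A)} or \textup{(B)} fails for some lift.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $V$ be a proper non-zero subrepresentation of $I_P(\tilde\chi)$, and let $I_\Lambda$ be the lattice of $\Lambda$-valued functions. Choose an open pro-$p$ subgroup $G_0$ with $0\neq V^{G_0}\neq I_P(\tilde\chi)^{G_0}$. Since $\Lambda$ is a valuation ring, $V^{G_0}\cap I_\Lambda$ is a direct summand of the finite free module $I_\Lambda^{G_0}$. Taking $G_0$-invariants is exact. So the image of $V\cap I_\Lambda$ in $I_P(\chi)$ is proper and non-zero.

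(2) Let $[\chi]$ be the Teichm\"uller lift. It has the same $W_\chi$ and $\Psi_\chi$ as $\chi$, which settles the case of (B). We twist $[\chi]$ by unramified characters, given by homomorphisms $\kappa$ from $Y_M$ to the kernel of $\Lambda^\times\to k^\times$. This kernel is divisible. So $\kappa(\beta)$ can be prescribed for any one $\beta\neq0$, which settles the case of (A).

Suppose that (C) fails, and put $Y_M^*=\Hom(Y_M,\Z)$. In the group $Y_M^*\rtimes W(\Psi_\chi)$, the stabilizer of an open alcove is isomorphic to $\pi_1(\chi)$. It therefore contains an element of order $\ell$, whose linear part $w$ is non-trivial. Take a point of $Y_M^*[1/\ell]$ in the alcove, and let $\xi$ be the barycentre of its orbit under this element. The character $\kappa(y)=\exp(2\pi i\langle\xi,y\rangle)$ has $\ell$-power order and is fixed by $w$. It is non-trivial on every $\beta\in\Psi_\chi$. Thus $\tilde\chi=[\chi]\kappa$ is a lift with $\Psi_{\tilde\chi}=\emptyset$ and $w\in W_{\tilde\chi}$, and (B) fails for it.
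\end{proof}

\subsection{An Operator of Rank One}

Conditions (B) and (C) allow us to isolate one term in Proposition~\ref{Prop:Key}.

\begin{Lem}\label{Lem:Separate}
If $\chi$ satisfies \textup{(B)} and \textup{(C)}, there are finitely many $z_i,z_i'\in\Z[Y_M]$, and an element $u\in\Z[Y_M]$ with $u(\chi)\neq0$, such that for $x\in W_\eta(M)$,
\[
\sum_iz_i'\,x(z_i)=\begin{cases}u\,a_P^0,&x=1,\\0,&x\neq1.\end{cases}
\]
\end{Lem}

\begin{proof}
For $\mathbf z=\sum z_i'\otimes z_i$ write $\mathbf z(x)=\sum z_i'\,x(z_i)$. This is multiplicative in $\mathbf z$. Let $\Psi_\chi^+$ be the part of $\Psi_\chi$ that comes from $\Sigma_P$.

Consider the connected subgroup of $\hat C$ with maximal torus $\hat Z$ and roots $\Psi_\chi$. Its fundamental group is $\pi_1(\chi)$. Let $d$ be the order of the torsion subgroup, so that $d\neq0$ in $k$ by (C). The group has a central cover of degree $d$ with simply connected derived group. The character lattice $Y_1$ of the cover satisfies $dY_1\subset Y_M\subset Y_1$.

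The torus-equivariant $K$-group of the flag variety of this cover is spanned over $\Z[Y_1]$ by line bundles \cite[\S1]{KL}, \cite[\S6.1]{CG}. Expand the class of the base point in this way, and restrict it to the fixed points. We get $\mathbf z_1\in\Z[Y_1]\otimes\Z[Y_1]$ with
\[
\mathbf z_1(1)=\prod_{\beta\in\Psi_\chi^+}(1-\theta_\beta),\qquad\mathbf z_1(x)=0\quad\text{for }1\neq x\in W(\Psi_\chi).
\]
Apply the ring homomorphism $\theta_y\mapsto\theta_{dy}$ to both factors. The result lies in $\Z[Y_M]\otimes\Z[Y_M]$ and has the same vanishing. Its value at $1$ is multiplied by $\prod(1+\theta_\beta+\dots+\theta_\beta^{d-1})$, and this factor takes the non-zero value $d^{|\Psi_\chi^+|}$ at $\chi$.

By (B), any other $x\in W_\eta(M)$ moves $\chi$. For each such $x$, choose $y$ with $(\theta_y-\theta_{xy})(\chi)\neq0$, and multiply by $1\otimes\theta_y-\theta_{xy}\otimes1$. This kills the value at $x$, and multiplies the value at $1$ by $\theta_y-\theta_{xy}$. Finally, multiply by the factors of $a_P^0$ with $\beta\notin\Psi_\chi$. They do not vanish at $\chi$.
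\end{proof}

Put $h_i=h_{z_i,1}$. Proposition~\ref{Prop:Key} and Lemmas~\ref{Lem:Identify}(1) and \ref{Lem:Separate} give
\begin{equation}\label{Eq:RankOne}
\sum_iz_i'\;\phi\circ h_i=u\,a_P\,b_{\bar P}\,\epsilon(\phi)\,\pr\qquad\text{for all }\phi\in E .
\end{equation}

\subsection{Poles of Intertwining Operators}

We prove part (3). The functions $J^*_{Q|Q'}f$ are $\Lambda$-valued, so only the compactness of their support is at issue. We may therefore take $\Lambda=\C$. The operators $J_{Q|Q'}$ and the elements $a_{Q|Q'}$ both factor along a minimal gallery. By induction in stages, we may then assume that $P$ is maximal. We must show that $J^*_{\bar P|P}$ is regular at every $\chi$. All the $\beta$ occurring in $\Sigma_P$ are now positive multiples of one another.

Suppose first that $|\chi_\beta(\varpi)|>1$ for these $\beta$. Then $W_\chi=1$, $\Psi_\chi=\emptyset$ and $b_{\bar P}(\chi)\neq0$. The left side of \eqref{Eq:RankOne} lies in $E$, and $\pr$ is onto. So $u\,a_Pb_{\bar P}\,\epsilon(\phi)\in A_M$ for all $\phi\in E$. The form $\ev\circ J_{\bar P|P}$ vanishes on the other eigenspaces of $r(\I_P)$. Hence $\ev\circ(u\,b_{\bar P}J^*_{\bar P|P})$ is $A_M$-valued on $\I_P$. By $G$-equivariance, $u\,b_{\bar P}J^*_{\bar P|P}$ maps $\I_P$ into $\I_{\bar P}$. So $J^*_{\bar P|P}$ is regular at $\chi$.

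Suppose next that $|\chi_\beta(\varpi)|\leq1$. Take $w$ as in Lemma~\ref{Lem:Identify}(2). By Proposition~\ref{Prop:Key},
\[
a_P^+\,J^*_{P|\bar P}\circ\sigma=a_P^+b_{\bar P}\,\phi_w=\phi_1\circ h_{1,w}\in E .
\]
As $\sigma$ is onto, $a_P^+J^*_{P|\bar P}$ is everywhere regular. Exchanging the roles of $P$ and $\bar P$, so is $a_{\bar P}^+J^*_{\bar P|P}$. The factors of $a_{\bar P}^+$ are $1-q^{n/2}\theta_{-\beta}$ with $n>0$, and none of them vanishes at $\chi$. This proves (3).

\subsection{Unique Irreducible Quotient and Irreducibility}

We prove part (4). Write $J^*=J^*_{\bar P|P}(\chi)$, and let $V\subset I_P(\chi)$ be a subrepresentation with $J^*V\neq0$. Since $J^*V$ is $G$-stable, $\ev\circ J^*$ is non-zero on $V$. It is then non-zero on $r(V)^\eta=\Hom_G(\Pi,V)$. Choose $\bar\phi:\Pi\to V$ on which it does not vanish, and lift $\bar\phi$ to $\phi\in E$. Specializing \eqref{Eq:RankOne} at $\chi$ gives
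\[
\sum_iz_i'(\chi)\;\bar\phi\circ h_i=u(\chi)\,b_{\bar P}(\chi)\,\ev(J^*\bar\phi)\;\overline{\pr}.
\]
The left side has its image in $V$. The right side is a non-zero multiple of the surjection $\overline{\pr}:\Pi\to I_P(\chi)$. Hence $V=I_P(\chi)$.

We also have $\ev(J^*\overline{\pr})=a_P(\chi)$. If this is non-zero, then $\ker J^*$ is proper, so it is the unique maximal subrepresentation. This proves (4).

If (A) holds as well, then $J^*$ is injective by \eqref{Eq:Composite} and part (3). By part (4), $I_P(\chi)$ is irreducible. Together with Lemmas~\ref{Lem:Complex} and \ref{Lem:Lift}, this proves (1) and (2). \qed

\section{Operators from the Springer Fibre}\label{Sec:Springer}

This section proves Proposition~\ref{Prop:Key}. We write $\mathrm K$ for Grothendieck groups of equivariant coherent sheaves. Their general properties are taken from \cite[Chapter 5]{CG}.

\subsection{The Steinberg Variety}

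Let $H\subset\hat G$ be generated by the root subgroups for $R_\eta$ and by the preimage of $W_\eta$ in $N_{\hat G}(\hat T)$. Its identity component $H^\circ$ contains $\hat M$ and has root system $R_\eta$, and $H/H^\circ=\Omega$. Let $B_H\subset H^\circ$ be the Borel subgroup with roots $R_\eta^+$, and let $\mathfrak n$ be its nilradical. Put
\[
\mathbf H=H\times\C^\times,\qquad\tN=H\times^{B_H}\mathfrak n,\qquad\cZ=\tN\times_\fh\tN ,
\]
where $v\in\C^\times$ acts on $\fh=\operatorname{Lie}H$ by $v^2$. Then $\mathrm K^{\mathbf H}(\tN)=\Z[v^{\pm1}][Y]$, and $\theta_y$ is the line bundle of weight $y$ at the base point. A class $\zeta\in\mathrm K^{\mathbf H}(\cZ)$ acts on this ring by
\[
\zeta*a=p_{1*}(\zeta\otimes p_2^*a).
\]

\begin{Lem}\label{Lem:KL}
At $v=q^{1/2}$, the operator $a\mapsto\zeta*a$ is the natural action on $A$ of an element of $\cH$.
\end{Lem}

\begin{proof}
The group $\Omega=N_H(B_H)/B_H$ acts on $\tN$ over $\fh$, and acts on $\mathrm K^{\mathbf H}(\tN)$ in the natural way. Up to this action, $\cZ$ is a disjoint union of copies of the variety induced from the Steinberg variety of $H^\circ$. So we may assume that $H$ is connected.

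Suppose that $H$ is the product of a simply connected semisimple group and a torus. By the theorem of Kazhdan--Lusztig and Ginzburg \cite[Theorem 7.2.5 and \S7.6]{CG}, the convolution ring $\mathrm K^{\mathbf H}(\cZ)$ is generated by the line bundles on the diagonal and the structure sheaves of the components attached to the simple roots. The former act by multiplication. The component for $\alpha$ acts by restricting to a divisor of normal weight $v^2\theta_\alpha$, pushing and pulling along a $\mathbb P^1$-fibration, and pushing forward again. It therefore sends $a$ to
\[
(1-v^{-2}\theta_{-\alpha})\Big(\frac a{1-\theta_\alpha}+\frac{s_\alpha a}{1-\theta_{-\alpha}}\Big)=(1-v^{-2}\theta_{-\alpha})a+v^{-2}\,\frac{1-v^2\theta_\alpha}{1-\theta_\alpha}(s_\alpha a-a).
\]
At $v=q^{1/2}$ this operator lies in $\cH$.

In general, pass to a finite central cover of this form, with character lattice $Y'\supset Y$. The operator is then a linear combination of terms $\theta_yD_{\alpha_1}\cdots D_{\alpha_m}$ with $y\in Y'$. Both $\zeta$ and the $D_\alpha$ preserve the grading by $Y'/Y$. So the terms with $y\notin Y$ can be dropped.
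\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Key}}

Put
\[
\mathbf C=\{(c\cdot(2\rho_M)(v)^{-1},v): c\in\hat C\cap H,\ v\in\C^\times\},
\]
and let $\mathbf S\subset\mathbf C$ be the subgroup where $c\in\hat Z$. The stabilizer $\mathbf H_e$ of $e$ is the semidirect product of $\mathbf C$ and a unipotent normal subgroup. The group $\mathbf S$ is a maximal torus of $\mathbf C$, and $N_{\mathbf C}(\mathbf S)/\mathbf S=W_\eta(M)$.

We keep $v$ as a variable until the last step, and read $q$ as $v^2$ in the definitions of $\iota$, $a_P$ and $b_{\bar P}$. Restriction of characters from $\hat T\times\C^\times$ to $\mathbf S$ is then $\iota$.

Let $\cB_e\subset\tN$ be the fibre over $e$. It contains the $\mathbf S$-fixed points $p_x=(e,xB_H)$, $x\in\cW$. The restriction of $a\in\mathrm K^{\mathbf H}(\tN)$ to $p_x$ is $\iota(xa)$. A representative in $\mathbf C$ of $x\in W_\eta(M)$ sends $p_w$ to $p_{xw}$.

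\smallskip\noindent\emph{Step 1: a class on the fibre.}
Let $\mathbf B\supset\mathbf S$ be the Borel subgroup of $\mathbf C^\circ$ whose roots come from $\Sigma_P$. The $\mathbf S$-equivariant class $z\cdot[\cO_{(p_1,p_w)}]$ on $\cB_e\times\cB_e$ extends to a $\mathbf B$-equivariant class. Equivalently, it extends to a $\mathbf C$-equivariant class on $\mathbf C/\mathbf B\times\cB_e\times\cB_e$. Push this forward to $\zeta_e\in\mathrm K^{\mathbf C}(\cB_e\times\cB_e)$. The localization formula on $\mathbf C/\mathbf B$ gives
\begin{equation}\label{Eq:Induced}
\zeta_e=\sum_{x\in W_\eta(M)}x\big(z/a_P^0\big)\,[\cO_{(p_x,p_{xw})}]
\end{equation}
in $\mathbf S$-equivariant $K$-theory, tensored with the fraction field of the representation ring.

\smallskip\noindent\emph{Step 2: extension.}
Let $O=\mathbf H\cdot e$, and let $\cZ_O\subset\cZ_{\bar O}$ be the parts of $\cZ$ over $O$ and over its reduced closure. Then
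\[
\mathrm K^{\mathbf H}(\cZ_O)=\mathrm K^{\mathbf H_e}(\cB_e\times\cB_e)=\mathrm K^{\mathbf C}(\cB_e\times\cB_e).
\]
Equivariant coherent sheaves extend from an open subset. So $\zeta_e$ is the restriction of a class $\zeta\in\mathrm K^{\mathbf H}(\cZ_{\bar O})$. Regard $\zeta$ as a class on $\cZ$, and let $h=\sum c_uu\in\cH$ be the element given by Lemma~\ref{Lem:KL}.

\smallskip\noindent\emph{Step 3: restriction to a slice.}
Let $\mathsf V\subset\fh$ be the Slodowy slice at $e$ defined by $\varphi$. It is $\mathbf C$-stable, the action map $\mathbf H\times\mathsf V\to\fh$ is smooth, and $\mathsf V\cap\bar O$ is the reduced point $e$. By smoothness, restriction over $\mathsf V$ is exact on $\mathbf H$-equivariant sheaves and commutes with proper pushforward. For the same reason, the preimage $\widetilde{\mathsf V}\subset\tN$ of $\mathsf V$ is smooth. If $i:\cB_e\to\widetilde{\mathsf V}$ is the inclusion, we obtain
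\[
(\zeta*a)|_{\widetilde{\mathsf V}}=i_*p_{1*}\big(\zeta_e\otimes p_2^*(a|_{\cB_e})\big).
\]
Let $\lambda=\sum(-1)^j\Lambda^jT^*_{p_1}\widetilde{\mathsf V}$ be the alternating sum of the exterior powers of the cotangent space at $p_1$. Substitute \eqref{Eq:Induced}, and restrict to $p_x$ for $x\in\cW$. This gives
\begin{equation}\label{Eq:Restriction}
\iota\big(x(\zeta*a)\big)=\begin{cases}x\big(z\lambda/a_P^0\big)\,\iota(xwa),&x\in W_\eta(M),\\0,&\text{otherwise.}\end{cases}
\end{equation}

\smallskip\noindent\emph{Step 4: the tangent weights.}
The normal space to $\mathsf V$ at $e$ is $[\fh,e]\cong\fh/\fh^e$, where $\fh^e$ is the centralizer of $e$. So, with adjoint actions on the right,
\[
T_{p_1}\widetilde{\mathsf V}=\fh/\mathfrak b_H+v^2\mathfrak n-\fh/\fh^e
\]
as a virtual representation of $\mathbf S$. Write $\fh=\bar\fu\oplus\hat{\mathfrak m}\oplus\fu$ with $\fu=\fh\cap\hat\fu_P$. The terms coming from $\hat{\mathfrak m}$ cancel, because $e$ is principal in $\hat{\mathfrak m}$. What remains is
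\[
\bar\fu^e+v^2\big(\fu/[e,\fu]\big).
\]
Each string $(\beta,n)\in\Sigma_P$ with $\eta\circ\beta=1$ contributes a highest weight to the first term, namely $v^{-n}\theta_{-\beta}$. It contributes a lowest weight to the second, namely $v^{n+2}\theta_\beta$. Hence
\[
\lambda=\prod(1-v^n\theta_\beta)(1-v^{-n-2}\theta_{-\beta})=a_Pb_{\bar P}.
\]

\smallskip\noindent\emph{Step 5: comparison.}
Put $v=q^{1/2}$. The left side of \eqref{Eq:Restriction} becomes $\sum_u\iota(xc_u)\,\iota(xua)$. The homomorphisms $a\mapsto\iota(xua)$ are distinct, hence linearly independent. So $\iota(xc_u)=0$, except when $x\in W_\eta(M)$ and $u=w$, in which case it equals $x(z\,a_P^+b_{\bar P})$. By \eqref{Eq:Action}, the element $h_{z,w}=h$ has the required property. \qed

\section{The Schwartz Space}\label{Sec:Schwartz}

Now let $\Lambda=k=\C$, and let $G$ be semisimple and simply connected. Braverman and Kazhdan \cite{BK2} construct unitary operators $\cF_{Q|Q'}:L^2(X_{Q'})\to L^2(X_Q)$. These commute with $G\times T$ and satisfy $\cF_{Q|Q'}\cF_{Q'|Q''}=\cF_{Q|Q''}$. After Mellin transform, $\cF_{Q|Q'}$ is $J_{Q|Q'}(\chi)$ multiplied by the Tate factors $\gamma(-\frac n2,\chi_\beta)$ for $(\beta,n)\in\Sigma_{Q'}\setminus\Sigma_Q$. On the $\eta$-eigenspace this reads
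\begin{equation}\label{Eq:BK}
\cF_{Q|Q'}=u\,b_{Q'|Q}^{-1}\,J^*_{Q|Q'},\qquad u\in A_M^\times .
\end{equation}
Sign conventions affect only $u$, and we keep this letter for unspecified units. Since each $\theta_\beta$ is unitary, $b_{Q'|Q}^{-1}$ acts by a product of convergent geometric series. The \textbf{Schwartz space} is
\[
\cS(X_P)=\sum_Q\cF_{P|Q}\,C_c^\infty(X_Q).
\]

Let $\omega$ run over the fundamental weights that are characters of $M$, for a Borel subgroup contained in $Q$. They form a basis of $\Hom(Y_M,\Z)$. Let $v_\omega$ be a highest weight vector of the fundamental representation $V_\omega$, and put $x_\omega(g)=g^{-1}v_\omega$. The maps $x_\omega$ embed $X_Q$ in $\prod V_\omega$, and the closure of the image is the affine closure $\overline X_Q$. A subset of $X_Q$ is \textbf{bounded} if it is relatively compact in $\overline X_Q$.

A function is \textbf{smooth} if it is fixed by an open subgroup of $G$. By the Iwasawa decomposition, a smooth function is a finite sum of eigenfunctions of $T(\cO)$.

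\begin{Thm}\label{Thm:Schwartz}
For a smooth function $f\in L^2(X_P)$, the following are equivalent:
\begin{enumerate}
\item[(a)] $f\in\cS(X_P)$.
\item[(b)] $\cF_{Q|P}f$ has bounded support for every $Q$.
\item[(c)] Every $\eta$-component $f_\eta$ of $f$ satisfies $b_Q\cF_{Q|P}f_\eta\in\I_Q$ for every $Q$.
\end{enumerate}
Moreover, $\cS(X_P)$ is stable under multiplication by the locally constant functions on $\overline X_P$, and it contains $C_c^\infty(\overline X_P)$.
\end{Thm}

For maximal $P$, condition (c) is the condition on good sections by which the Schwartz space is defined in \cite{GHL}. So the two definitions agree in all types.

\begin{proof}
We may assume that $f=f_\eta$. A smooth $\eta$-eigenfunction on $X_Q$ is uniquely a formal sum $\sum_{y\in Y_M}\theta_yf_y$, with each $f_y$ supported on the image of $G(\cO)$. All the $f_y$ lie in one finite-dimensional space. Use $G(\cO)$-invariant norms with $\|v_\omega\|=1$. Then $\|x_\omega\|=q^{-\langle\omega,y\rangle}$ on the support of $\theta_yf_y$. So the support is bounded if and only if the indices $y$ lie in a translate of the cone
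\[
Y_Q^+=\{y:\langle\omega,y\rangle\geq0\text{ for all }\omega\}.
\]
This cone contains the $\beta$ occurring in $\Sigma_Q$, and $Y_{\bar Q}^+=-Y_Q^+$.

\smallskip\noindent\emph{The equivalences.}
By Theorem~\ref{Thm:Main}(3) and \eqref{Eq:BK}, we have $b_Q\cF_{Q|Q'}\I_{Q'}\subset\I_Q$. So (a) implies (c). Expanding $b_Q^{-1}$ shows that (c) implies (b).

Assume (b), and consider the identity
\[
b_Q\cF_{Q|P}f=u\,J^*_{Q|\bar Q}\big(\cF_{\bar Q|P}f\big).
\]
The indices on the left lie in a translate of $Y_Q^+$. By Theorem~\ref{Thm:Main}(3), $J^*_{Q|\bar Q}$ is a matrix of Laurent polynomials at each level. So the indices on the right lie in a translate of $-Y_Q^+$. Two such translates meet in a finite set, which gives (c).

Assume (c). Then $b_Qf\in\cF_{P|Q}\I_Q\subset\cS(X_P)$ for every $Q$. For any $\chi$ there is a $Q$ with $|\chi_\beta(\varpi)|\leq1$ on $\Sigma_Q$, and for this $Q$ we have $b_Q(\chi)\neq0$. So the $b_Q$ generate the unit ideal of $A_M$, and (a) follows.

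\smallskip\noindent\emph{Locality.}
The support of $f\in\cS(X_P)$ is bounded. On a compact set, a locally constant function on $\overline X_P$ is a linear combination of products of functions $\psi\circ x_\omega$ with $\psi\in C_c^\infty(V_\omega\setminus0)$, the empty product being allowed. So it suffices to multiply by one such function. We may assume that $\psi$ is an eigenfunction for scaling by $\cO^\times$, and that $f=\cF_{P|Q}f'$ with $f'\in\I_Q$.

Let $P_\omega=LU_\omega\supset P$ be the stabilizer of the line through $v_\omega$, and put $Q'=(Q\cap L)U_\omega$. The map $x_\omega$ is also defined on $X_{Q'}$. Let $f''=\cF_{Q'|Q}f'$. By Theorem~\ref{Thm:Main}(3), $f''\in b_{Q|Q'}^{-1}\I_{Q'}$. Every string in $\Sigma_{Q'}\setminus\Sigma_Q$ has $\langle\omega,\beta\rangle>0$. Hence only finitely many terms of the expansion of $f''$ meet the support of $\psi\circ x_\omega$. So $(\psi\circ x_\omega)f''$ is compactly supported on $X_{Q'}$.

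On the other hand, the strings that separate $P$ from $Q'$ have $\langle\omega,\beta\rangle=0$. For them, multiplication by $\psi\circ x_\omega$ commutes with $\theta_\beta$ and does not change $\eta\circ\beta$. It also commutes with $J_{P|Q'}$, which integrates over a unipotent subgroup of $L$. It therefore commutes with the bounded operator $b_{Q'|P}^{-1}J^*_{P|Q'}$. Now write $f=\cF_{P|Q'}f''$ and apply \eqref{Eq:BK}, noting that the units $u$ only translate supports. We find that $(\psi\circ x_\omega)f\in\cF_{P|Q'}C_c^\infty(X_{Q'})\subset\cS(X_P)$.

\smallskip\noindent\emph{Functions on the closure.}
Take $\eta=1$, and let $1_Q$ be the characteristic function of the image of $G(\cO)$ in $X_Q$. The Gindikin--Karpelevich formula and \eqref{Eq:Telescope} give $J^*_{Q|P}1_P=b_{Q|P}1_Q$. Hence $b_Q\cF_{Q|P}(b_P^{-1}1_P)=u\,1_Q$, and $b_P^{-1}1_P\in\cS(X_P)$ by (c).

Each simple coroot $\alpha\notin\Delta_M$ is the lowest weight of a string $(\bar\alpha,n_\alpha)\in\Sigma_P$, and $\delta_P^{1/2}(\alpha(\varpi))=q^{-1-n_\alpha/2}$. So the characteristic function of the set where all $\|x_\omega\|\leq1$ is
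\[
\sum_{y\in Y_P^+}\delta_P^{1/2}(y(\varpi))\,\theta_y1_P=\prod_\alpha(1-q^{-1-n_\alpha/2}\theta_{\bar\alpha})^{-1}\,1_P\ \in\ A_M\,b_P^{-1}1_P\subset\cS(X_P).
\]
Any element of $C_c^\infty(\overline X_P)$ is the product of a locally constant function and a translate of this function. By locality, it lies in $\cS(X_P)$.
\end{proof}

\end{document}
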